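# Weakly interacting Anderson insulators are stable to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider lattice fermions in any dimension whose one-body Hamiltonian is a fixed, completely localized Anderson model, with a finite-range interaction of strength $\varepsilon$. We prove that the Lieb–Robinson velocity is $O(|\varepsilon|^p)$ for every $p$. Up to time $|\varepsilon|^{-p}$, the light cone is logarithmic and local memory persists. The bounds are uniform in the volume, and the hopping is not a small parameter. In one dimension they hold at every disorder strength. The proof combines a local comparison of dynamics with a new small-denominator estimate for integer combinations of Anderson eigenvalues.

## 1. Problem and results

### 1.1 Setting

Let $|x|$ be the sup norm on $\mathbb Z^d$, let $Q_r=\{x:|x|\le r\}$, and write $x\sim y$ for nearest neighbours. A *box* is a product of finite integer intervals. Let $(V_x)$ be i.i.d. random variables with a bounded, compactly supported density. On a box $B$ with $N$ sites, set
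$$(h_B\psi)(x)=-\sum_{y\in B,\ y\sim x}\psi(y)+V_x\psi(x).$$
Denote its eigenvalues by $E_1\le\dots\le E_N$ and its real orthonormal eigenfunctions by $\psi_j$. *Complete localization* means that there are $C_0,\mu_0>0$ such that, for all boxes $B$ and all $x,y\in B$,
$$\mathbb E\sum_j|\psi_j(x)\psi_j(y)|\le C_0e^{-\mu_0|x-y|}.\tag{Loc}$$
This holds for every such density when $d=1$ [17], and at large disorder in every dimension [18].

Let $\Lambda$ be a finite cube. For $X\subset\Lambda$, let $\mathcal A_X$ be the algebra generated by the fermion operators $a_x,a_x^*$ with $x\in X$. Put $n_x=a_x^*a_x$ and
$$H=-\sum_{x\sim y}a_x^*a_y+\sum_xV_xn_x+\varepsilon\sum_{Z\subset\Lambda}W_Z,\qquad \tau_t(A)=e^{itH}Ae^{-itH}.$$
Here $W_Z\in\mathcal A_Z$ is deterministic, even and self-adjoint, with $\|W_Z\|\le1$. It vanishes unless $\operatorname{diam}Z\le r_0$, where $r_0\ge1$.

Constants may depend on $d,r_0,C_0,\mu_0$ and the law of $V_0$. They never depend on $\Lambda$, $W$, $\varepsilon$ or time.

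### 1.2 The problem and previous results

The many-body localization problem asks whether a given Anderson insulator survives a weak interaction at positive energy density [2, 3]. For $d\ge2$, or for a long localization length, it is not expected to survive forever [4]. What is expected in all cases is *asymptotic localization*, in the terminology of [5]: delocalization is slower than any power of $\varepsilon$. The best previous results are as follows.

* **No interaction.** For $\varepsilon=0$, localization gives a zero-velocity Lieb–Robinson bound (Hamza, Sims and Stolz [6]).
* **The atomic limit.** McDonough, Lemm and Lucas [7] prove a superpolynomially small velocity in any dimension for perturbations of non-resonant *classical* Hamiltonians. See also [8]. The hopping is part of their perturbation, so at fixed hopping their bound does not tend to zero with the interaction. The one-dimensional results [9, 10] reach infinite times, but they also require small hopping, and [9] assumes a level-spacing hypothesis.
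* **Restricted states or interactions.** Localization or logarithmic light cones are known for a fixed number of particles [11], for the random XXZ chain in fixed energy intervals above the ground state [12], and for sparse interactions [13].
* **Beyond the atomic limit.** De Roeck, Huveneers and Prośniak [14] prove asymptotic localization for the classical Klein–Gordon chain in $d=1$. Their denominator estimate uses that the frequencies are square roots of Anderson eigenvalues. They point out that it fails when the frequencies are the eigenvalues themselves, which is the case here.
* **Denominators.** Klopp [16] treats correlations of two eigenvalues. Fishman, Krivolapov and Soffer [15] study general integer combinations in $d=1$, after discarding a set of realizations and without a power-law rate.

Outside the atomic limit, I know of no slow-propagation bound for extensive interactions and general states beyond the time $1/|\varepsilon|$ given by Duhamel's formula.

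### 1.3 Results

Say that an operator $O$ is *localized in* $Y$ if it commutes with $a_x$ and $a_x^*$ for all $x\notin Y$. Even elements of $\mathcal A_Y$ have this property. So does $O(-1)^{\sum n_x}$ for odd $O\in\mathcal A_Y$, so the next theorem also covers anticommutators of odd operators.

**Theorem 1 (light cone).** Assume (Loc). For every integer $p\ge1$ there are $\varepsilon_p,\mu_p,C_p>0$ such that the following holds for $|\varepsilon|\le\varepsilon_p$. If $A\in\mathcal A_X$ and $O$ is localized in $Y\neq\emptyset$, both deterministic, then for all $t\ge0$,
$$\mathbb E\sup_{|u|\le t}\|[\tau_u(A),O]\|\le C_p\|A\|\|O\|\,(1+t)\,e^{|\varepsilon|^pt}\sum_{x\in X}e^{-\mu_p\operatorname{dist}(x,Y)}.$$

Thus the light cone is logarithmic for $t\le|\varepsilon|^{-p}$, and its asymptotic velocity is at most $|\varepsilon|^p/\mu_p$. By the Jordan–Wigner transformation, this includes the random-field XXZ chain with small anisotropy, at any nonzero field strength and at all energies.

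Let $\langle A\rangle=2^{-|\Lambda|}\operatorname{Tr}A$ and $\|A\|_2=\langle A^*A\rangle^{1/2}$.

**Theorem 2 (transport and memory).** Assume (Loc). After adjusting $\varepsilon_p$ and $C_p$, the following hold for $0<|\varepsilon|\le\varepsilon_p$.

(a) Suppose each $W_Z$ conserves the particle number. Let $\mathcal N$ count the particles in $\{x\in\Lambda:x_1\le0\}$. Then for all $t\ge0$,
$$\mathbb E\|\tau_t(\mathcal N)-\mathcal N\|\le C_p|\Lambda|^{(d-1)/d}\big(\log(2+t)+|\varepsilon|^pt\big).$$

(b) There is $c_*>0$, independent of $p$, such that if $\Lambda$ has side at least $C_p$, then for all $x\in\Lambda$ and $0<T\le|\varepsilon|^{-p}$,
$$\mathbb E\Big\|\frac1T\int_0^T\tau_t(2n_x-1)\,dt\Big\|_2\ge c_*.$$

Part (a) bounds the long-time current per unit area by $C_p|\varepsilon|^p$ in every initial state. The quantity in (b) would be close to zero if the system had thermalized.

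The one-body input is the following estimate. It holds in every dimension and does not require (Loc).

**Theorem 3 (non-resonance).** For every integer $k\ge1$ there are $C,L_*<\infty$ and $\alpha\in(0,1]$ with the following property. For every box $B$ with all sides at least $L_*$, every $E_*\in\mathbb R$ and every $\delta\in(0,1)$,
$$\mathbb P\Big(\exists\,\nu\in\mathbb Z^N:\ 0<\|\nu\|_1\le k,\ \Big|\sum_j\nu_jE_j-E_*\Big|\le\delta\Big)\le CN^C\delta^\alpha.$$

The dependence of the constants on $p$ and $k$ is not made explicit. No claim of localization for infinite times is made.

### 1.4 Method

We start from the comparison principle of Acuña Flores, Henheik, Lemm and Toniolo [1]. One restricts the dynamics to a block in which the whole interaction is small in norm, compares it there with a solvable dynamics, and returns to the full system by Duhamel's formula.

In [1] the block has radius proportional to $t$, which requires $|\varepsilon|t^{d+1}\ll1$. We use blocks of radius $O(\log(1/|\varepsilon|))$ and compare to high order, as suggested in the outlook of [1]. The comparison then shows that the boundary of the block is not reached, and this justifies the restriction.

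Two further ingredients are needed. The small denominators are controlled by Theorem 3, which rests on a transcendence argument (Sections 2 and 3). Resonant blocks are handled by adapting the finite-volume fractional-moment criterion of Aizenman, Schenker, Friedrich and Hundertmark [19] from Green functions to commutators (Section 5).

## 2. Squares of eigenfunctions are locally independent

As in [15, 16], we bound from below the gradient $\sum_j\nu_j\psi_j(\cdot)^2$ of $\sum_j\nu_jE_j$. The new point is that a single polynomial condition on the potential, in a window of fixed size, prevents this gradient from vanishing.

Consider functions $u_1,\dots,u_n$ on $Q_{m+1}$ satisfying
$$\sum_{y\sim x}u_i(y)=(V_x-E_i)u_i(x),\qquad x\in Q_m.\tag{1}$$
In this section $E_1,\dots,E_n$ are arbitrary parameters.

**Lemma 4.** For every $n$ there is $m$ with the following property. Let $F$ be a field containing $\mathbb Q$. Let $V_x\in F$, $x\in Q_m$, be algebraically independent over $\mathbb Q$, and let $E_1,\dots,E_n\in F$ be distinct. If $u_i:Q_{m+1}\to F$ satisfy (1) and $\sum_iu_i^2=0$ on $Q_{m+1}$, then $u_i(0)=0$ for all $i$.

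*Proof.* Write $u=(u_1,\dots,u_n)$ and $\kappa(r)=\#\{x\in Q_r:u(x)\ne0\}$. Fix an integer $r$ with $n\le r\le m$. Let $K$ be the field generated by the $E_i$ and by the values of the $u_i$ on $Q_{r+1}\setminus Q_{r-1}$. Its transcendence degree over $\mathbb Q$ is at most
$$T=n\big(1+\kappa(r+1)-\kappa(r-1)\big).$$

*Step 1: few sites are exceptional.* Let $e$ be one of the $2d$ unit coordinate vectors. For $-r\le j\le r+1$ put
$$F_j=K(V_y:\ y\in Q_r,\ y\cdot e<j).$$
We claim that $u(y)\in F_j^n$ for all $y\in Q_{r+1}$ with $y\cdot e\le j$. This is clear for $j=-r$. If it holds for $j$, then (1) gives, for $x\in Q_r$ with $x\cdot e=j$,
$$u(x+e)=V_x\,u(x)+w,\qquad u(x),\,w\in F_j^n.\tag{2}$$
Every $y\in Q_{r+1}$ with $y\cdot e=j+1$ is either such an $x+e$ or lies outside $Q_{r-1}$. The claim follows by induction.

Call $x\in Q_r$ *$e$-exceptional* if $V_x$ is algebraic over $F_{x\cdot e}$. By induction on $j$, the field $F_j$ is algebraic over the field generated by $K$ and the non-exceptional $V_y$ with $y\cdot e<j$. Since $F_{r+1}$ has transcendence degree at least $|Q_r|$, at most $T$ sites are $e$-exceptional.

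Call $x\in Q_r$ *regular* if it is not $e$-exceptional for any $e$. At most $2dT$ sites of $Q_r$ fail to be regular.

*Step 2: $u$ vanishes away from exceptional sites.* Let $\beta_l(v,w)=\sum_iE_i^lv_iw_i$. Suppose that $x$ is regular and that $\beta_l(u(y),u(y))=0$ for all $y\sim x$. For each $e$, (2) gives
$$V_x^2\,\beta_l(u(x),u(x))+2V_x\,\beta_l(u(x),w)+\beta_l(w,w)=0.$$
The coefficients lie in $F_{x\cdot e}$, over which $V_x$ is transcendental, so they all vanish. Hence $\beta_l(u(x),u(x))=0$ and $\beta_l(u(x),u(x+e))=0$ for every $e$. Now (1) yields
$$\beta_{l+1}(u(x),u(x))=V_x\,\beta_l(u(x),u(x))-\sum_{y\sim x}\beta_l(u(x),u(y))=0.$$

Suppose $z\in Q_{r-n}$ and all sites of $z+Q_n$ are regular. By hypothesis $\beta_0(u,u)=0$ everywhere. By induction, $\beta_l(u,u)=0$ on $z+Q_{n-l}$ for $0\le l\le n$. In particular, $\sum_iE_i^lu_i(z)^2=0$ for $0\le l<n$. The Vandermonde matrix is invertible, so $u(z)=0$.

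Therefore $\kappa(r-n)\le2d(2n+1)^dT$. Put $\Theta=2dn(2n+1)^d$. Using the monotonicity of $\kappa$ and renaming $r-n$ as $r$, we get
$$\kappa(r)\le\Theta\big(1+\kappa(r+n+1)-\kappa(r)\big),\qquad0\le r\le m-n.\tag{3}$$

*Step 3: growth of the support.* Suppose $u(0)\ne0$. If $u(x)\neq0$ and $x+e\in Q_m$, equation (1) at $x+e$ gives a site $x'$ with $u(x')\ne0$, $|x'-x|\le2$ and $x'\cdot e>x\cdot e$. This is the standard cone property; see [23]. Iterating it gives $\kappa(4\Theta)\ge2\Theta$ if $m\ge4\Theta$.

For $4\Theta\le r\le m-n$, (3) now implies
$$\kappa(r+n+1)\ge\Big(1+\frac1{2\Theta}\Big)\kappa(r).$$
Take $m=4\Theta+J(n+1)$. Then $(1+1/(2\Theta))^J\le\kappa(m)\le(2m+1)^d$. This is false for a large $J$ depending only on $n$ and $d$. ∎

**Lemma 5.** With $m$ as in Lemma 4, there are an integer $a\ge1$ and a nonzero polynomial $P\in\mathbb Q[V_x:x\in Q_m]$ with the following property. For every $M$, all complex solutions of (1) with $|V_x|,|E_i|,|u_i(x)|\le M$ satisfy
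$$|P(V)|\,\Big|u_1(0)\prod_{i<j}(E_i-E_j)\Big|^a\le C_M\max_{x\in Q_{m+1}}\Big|\sum_iu_i(x)^2\Big|.$$

*Proof.* Treat the $V_x$ as indeterminates, and work in the polynomial ring over $\mathbb Q(V)$ in the variables $E_i$ and $u_i(x)$. Consider the ideal generated by the equations (1) and the polynomials $\sum_iu_i(x)^2$, $x\in Q_{m+1}$.

By Lemma 4, $G=u_1(0)\prod_{i<j}(E_i-E_j)$ vanishes at every zero of this ideal over the algebraic closure of $\mathbb Q(V)$. By Hilbert's Nullstellensatz, some power $G^a$ belongs to the ideal.

Clearing denominators expresses $P(V)G^a$, for some $P\ne0$, as a combination of the generators with coefficients in $\mathbb Q[V,E,u]$. This polynomial identity holds for all complex values of the variables. Its coefficients are bounded on bounded sets, which gives the inequality. ∎

## 3. Proof of Theorem 3

We use two known facts.

* **Minami's estimate** [20]. The probability that $h_B$ has at least two eigenvalues in an interval $I$ is at most $C(N|I|)^2$. Cover the bounded spectrum by overlapping intervals of length $2\xi$. Then, for $\xi\in(0,1)$,
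$$\mathbb P\big(\min_{i\ne j}|E_i-E_j|<\xi\big)\le CN^2\xi.\tag{4}$$
* **Polynomial sublevel sets** [21]. For a nonzero real polynomial $P$ and a bounded cube, there are $C,\beta>0$ such that the part of the cube where $|P|<\xi$ has Lebesgue measure at most $C\xi^\beta$.

There are at most $(2N+1)^k$ vectors $\nu$, so it suffices to treat one. Let its nonzero entries have indices $j_1,\dots,j_n$, where $n\le k$, and set $f=\sum_j\nu_jE_j$. Take $m,a,P$ from Lemma 5. Only finitely many values of $n$ occur, so we may choose $L_*\ge2^{d+2}(m+1)$ and all other constants uniformly in $n$.

*Step 1: an interior window.* We claim that there is $z$ with
$$z+Q_{m+1}\subset B,\qquad|\psi_{j_1}(z)|\ge cN^{-1/2}.\tag{5}$$
If $x,x+e\in B$, the eigenvalue equation at $x+e$ gives $x'\in B$ with $|\psi_{j_1}(x')|\ge c|\psi_{j_1}(x)|$. Here $(x'-x)\cdot e\in\{1,2\}$, and the other coordinates change by at most one.

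Start at a maximum of $|\psi_{j_1}|$. For $i=1,\dots,d$ in turn, take $t_i=2^{d-i}(m+1)$ such steps along the $i$th axis, away from the nearer of the two faces perpendicular to that axis. The farther face is initially at distance at least $3t_i$. So all steps are allowed, and the stage ends at distance at least $t_i$ from both faces. Later stages change the $i$th coordinate by at most $t_i-(m+1)$. This proves (5).

*Step 2: the gradient.* By (4) and the sublevel estimate, the following hold outside an event of probability at most $CN^2\xi+CN\xi^\beta$:

* all eigenvalue gaps are at least $\xi$;
* $|P|\ge\xi$ for the potential in every translate of $Q_m$ contained in $B$.

In that case $\partial f/\partial V_y=\sum_j\nu_j\psi_j(y)^2$ by first-order perturbation theory. Apply Lemma 5 to $u_i(x)=\sqrt{\nu_{j_i}}\,\psi_{j_i}(z+x)$, using complex square roots. With $b=1+an^2$, we obtain
$$\max_{y\in B}|\partial f/\partial V_y|\ge\zeta:=c(\xi/N)^b.$$

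*Step 3: one variable.* Fix $y$ and all potentials except $v=V_y$. Then $f$ is Lipschitz in $v$. Consider
$$R(v,w)=\prod_{(l_1,\dots,l_n)\in\{1,\dots,N\}^n}\Big(w-\sum_i\nu_{j_i}E_{l_i}(v)\Big).$$
It is symmetric in the eigenvalues, hence a polynomial in $(v,w)$. It is monic in $w$. Its degree in $v$ is at most $N^n$, because $|E_l(v)|\le C+|v|$.

Since $R(v,f(v))=0$, the equation $f(v)=w$ has at most $N^n$ solutions, except for the finitely many $w$ with $R(0,w)=0$. The area formula gives
$$\operatorname{Leb}\{v:|f-E_*|\le\delta,\ |f'|\ge\zeta\}\le\frac1\zeta\int_{|w-E_*|\le\delta}\#f^{-1}(w)\,dw\le\frac{2\delta N^n}{\zeta}.$$
Use the bounded density and sum over $y$ to obtain
$$\mathbb P(|f-E_*|\le\delta)\le CN^C\big(\xi+\xi^\beta+\delta\xi^{-b}\big).$$
Choosing $\xi=\delta^{1/(2b)}$ proves Theorem 3. ∎

## 4. Local comparison in one block

Fix an integer $n\ge1$. For a large real number $\ell$, put
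$$\eta=e^{-\mu_0\ell/2},\qquad\delta=\eta^{1/n},\qquad L=13n^2\ell.$$
From now on, $F\lesssim G$ means $F\le C\ell^CG$, where $C$ may depend on $n$.

Let $q=2(r_0+1)^d$. Take $\alpha$ and $L_*$ from Theorem 3 with $k=nq$, and put $s=\alpha/n\in(0,1]$. Suppose $\Lambda$ has side at least $L_*$. Fix $x\in\Lambda$ and set
$$B=(x+Q_L)\cap\Lambda,\qquad B^+=(x+Q_{L+r_0})\cap\Lambda.$$
For large $\ell$, the box $B$ has all sides at least $L_*$, and $N=|B|\lesssim1$. Decompose
$$H=H_B+H_{\Lambda\setminus B}+H_\partial,$$
where $H_\partial$ collects the terms meeting both $B$ and its complement. The operator $H_\partial$ is deterministic, belongs to $\mathcal A_{B^+}$, and satisfies $\|H_\partial\|\lesssim1$ for $|\varepsilon|\le1$. Let $\tau^B$ be the dynamics generated by $H_B$.

The modes $c_j=\sum_y\psi_j(y)a_y$ satisfy the canonical anticommutation relations, and
$$H_B=H_0+\varepsilon W^B,\qquad H_0=\sum_jE_jc_j^*c_j,\qquad W^B=\sum_{Z\subset B}W_Z.$$
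Let $y_j$ be a maximum point of $|\psi_j|$. Let $\mathcal M(r)$ be the unital algebra generated by the $c_j,c_j^*$ with $|y_j-x|\le r$. Finally, let $\Gamma_y=\{a_y+a_y^*,\ i(a_y-a_y^*)\}$ be the two Majorana operators at $y$.

**Proposition 6.** For $\ell\ge\ell_0(n)$ there is an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\lesssim\eta^s$ on which the following hold for $|\varepsilon|\le\delta^2$, $t\in\mathbb R$ and $\|A\|\le1$.

(a) If $A\in\mathcal M(\ell)$ or $A\in\Gamma_x$, then $\|[H_\partial,\tau_t^B(A)]\|\lesssim(1+|t|)\eta$.

(b) If $A$ is a function of the $c_j^*c_j$, then $\|\tau^B_t(A)-A\|\lesssim\delta+|t|\eta$.

*Proof.* Write $\nu\cdot E=\sum_j\nu_jE_j$. Let $\mathcal G$ be the event that

* $\sum_j|\psi_j(y)\psi_j(z)|\le\eta$ whenever $|y-z|>\ell$, and
* $|\nu\cdot E|>\delta$ whenever $\nu\in\mathbb Z^N$ and $0<\|\nu\|_1\le nq$.

By (Loc), Markov's inequality and Theorem 3, $\mathbb P(\mathcal G^c)\lesssim\eta+\delta^\alpha\lesssim\eta^s$. We work on $\mathcal G$ and assume $\ell\ge r_0$.

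*Step 1: truncation.* Since $|\psi_j(y_j)|\ge N^{-1/2}$, we have $|\psi_j(y)|\le N^{1/2}\eta$ when $|y-y_j|>\ell$.

For $y\in B$ and $\gamma\in\Gamma_y$, write $\gamma=\sum_j\psi_j(y)\hat\gamma_j$, where $\hat\gamma_j$ is the corresponding Majorana operator of mode $j$. Let $\gamma^\circ$ be the part of this sum with $|y_j-y|\le\ell$. The norm of a real combination of the $\hat\gamma_j$ equals the Euclidean norm of its coefficients. Hence
$$\|\gamma^\circ\|\le1,\qquad\|\gamma-\gamma^\circ\|\le N\eta.\tag{6}$$

Let $\mathcal P_k$ be the span of the monomials in the $c_j,c_j^*$ that have even degree at most $kq$ and whose centres $y_j$ form a set of diameter at most $3k\ell$. For $F\in\mathcal P_k$, let $|F|_k$ be the infimum, over all such representations, of the sum of the absolute values of the coefficients. Then $\|F\|\le|F|_k$. Even monomials with no common index commute, so
$$[\mathcal P_k,\mathcal P_l]\subset\mathcal P_{k+l},\qquad|[F,G]|_{k+l}\le2|F|_k|G|_l.\tag{7}$$

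Each $W_Z$ is a combination of at most $2^q$ even products of at most $q$ Majorana operators, with coefficients of modulus at most one. In $W^B$, replace each $\gamma$ by $\gamma^\circ$ and take the self-adjoint part. This gives $W^\circ\in\mathcal P_1$ with
$$|W^\circ|_1\lesssim1,\qquad\|W^B-W^\circ\|\lesssim\eta.$$

*Step 2: normal form.* We use the standard Schrieffer–Wolff recursion. Each monomial $M$ has a charge $\nu\in\mathbb Z^N$, defined by $[c_j^*c_j,M]=\nu_jM$. It satisfies $[H_0,M]=(\nu\cdot E)M$. Monomials of charge zero are functions of the $c_j^*c_j$.

Let $F\in\mathcal P_k$ be self-adjoint, with $k\le n$. Its decomposition $F=\sum_\nu F^{(\nu)}$ by charge is unique. It involves only $\|\nu\|_1\le nq$, and $(F^{(\nu)})^*=F^{(-\nu)}$. Put
$$D=F^{(0)},\qquad S=\sum_{\nu\ne0}\frac{F^{(\nu)}}{\nu\cdot E}.$$
Then $D^*=D$, $S^*=-S$, and
$$[S,H_0]+F=D,\qquad|D|_k\le|F|_k,\qquad|S|_k\le\delta^{-1}|F|_k.\tag{8}$$

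We now construct $S(z)=\sum_{k=1}^nz^kS_k$. The coefficient of $z^k$ in
$$\Psi(z)=e^{S(z)}(H_0+zW^\circ)e^{-S(z)}$$
is $[S_k,H_0]+F_k$. Here $F_1=W^\circ$, and for $k\ge2$ the operator $F_k$ is a fixed real linear combination of the terms
$$\operatorname{ad}_{S_{k_1}}\cdots\operatorname{ad}_{S_{k_l}}W^\circ\quad\Big(\sum k_i=k-1\Big),\qquad\operatorname{ad}_{S_{k_1}}\cdots\operatorname{ad}_{S_{k_l}}H_0\quad\Big(l\ge2,\ \sum k_i=k\Big).$$
Define $S_k$ and $D_k$ by applying (8) to $F_k$. In terms of the second type, the innermost commutator equals $D_{k_l}-F_{k_l}$. By (7) and induction, $F_k$ is a self-adjoint element of $\mathcal P_k$, and
$$|F_k|_k\lesssim\delta^{1-k},\qquad|S_k|_k\lesssim\delta^{-k}.$$

On a disc of radius $\varrho=\delta/(C\ell^C)$ we therefore have $\|S(z)\|\le1$ and $\|\Psi(z)\|\lesssim1$. For large $\ell$, $|\varepsilon|\le\delta^2\le\varrho/2$. Cauchy's estimate bounds the Taylor remainder of order $n+1$ at $z=\varepsilon$ by $\lesssim\delta^{n+1}\le\eta$. Writing now $S=S(\varepsilon)$ and $D=\sum_k\varepsilon^kD_k$, we obtain
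$$\|e^SH_Be^{-S}-H_0-D\|\lesssim\eta,\qquad\|S\|\lesssim\delta.$$

Let $\theta_t$ be the dynamics generated by $H_0+D$. Since $e^S$ is unitary, Duhamel's formula gives
$$\big\|\tau_t^B(A)-e^{-\operatorname{ad}_S}\,\theta_t\,e^{\operatorname{ad}_S}(A)\big\|\lesssim|t|\eta.\tag{9}$$
The dynamics $\theta_t$ fixes every function of the $c_j^*c_j$. Together with $\|S\|\lesssim\delta$, this proves (b).

*Step 3: the boundary is not reached.* The map $\operatorname{ad}_S$ sends $\mathcal M(r)$ into $\mathcal M(r+3n\ell)$. So does $\theta_t$, for every $t$. Indeed, $H_0+D$ is a combination of mutually commuting even monomials. Those containing no generator of $\mathcal M(r)$ cancel in the conjugation, and the others lie in $\mathcal M(r+3n\ell)$.

Truncate both exponential series $e^{\pm\operatorname{ad}_S}$ in (9) at order $n$. The error is $\lesssim\delta^{n+1}\le\eta$. Since $\ell+(2n+1)3n\ell\le10n^2\ell$, for $A\in\mathcal M(\ell)$ we get
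$$A_t\in\mathcal M(10n^2\ell)\quad\text{with}\quad\|\tau^B_t(A)-A_t\|\lesssim(1+|t|)\eta.$$

Every site $y\in B$ occurring in $H_\partial$ has $|y-x|>L-r_0$. Replace the Majorana operators at these sites by their truncations. This gives $H_\partial^\circ$ with $\|H_\partial-H^\circ_\partial\|\lesssim\eta$. It is an even polynomial in fermions outside $B$ and in modes with $|y_j-x|>L-2\ell>10n^2\ell$. Hence $[H_\partial^\circ,A_t]=0$, and
$$\|[H_\partial,\tau_t^B(A)]\|\le2\|H_\partial-H_\partial^\circ\|+2\|H_\partial^\circ\|\,\|\tau^B_t(A)-A_t\|\lesssim(1+|t|)\eta.$$
This proves (a) for $A\in\mathcal M(\ell)$. The case $A\in\Gamma_x$ follows from (6). ∎

## 5. Proof of Theorem 1

We first record a standard averaging inequality; compare [22].

**Lemma 7.** For $A\in\mathcal A_X$ and any operator $O$,
$$\|[A,O]\|\le\|A\|\sum_{y\in X}\sum_{\gamma\in\Gamma_y}\|[\gamma,O]\|.$$

*Proof.* The maps $O\mapsto(O+\gamma O\gamma)/2$ are commuting contractions, and each moves $O$ by $\|[\gamma,O]\|/2$. Apply all of them, for the Majorana operators in $X$, to obtain $\bar O$. Then $\bar O$ commutes with $\mathcal A_X$, and $\|O-\bar O\|\le\frac12\sum\|[\gamma,O]\|$. Finally, $\|[A,O]\|\le2\|A\|\|O-\bar O\|$. ∎

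Let $\sigma_t$ be the dynamics generated by $H_B+H_{\Lambda\setminus B}$. It agrees with $\tau_t^B$ on $\mathcal A_B$. We use Duhamel's formula in both orders:
$$\tau_t(A)-\sigma_t(A)=i\int_0^t\tau_{t-u}\big([H_\partial,\sigma_u(A)]\big)\,du=i\int_0^t\sigma_{t-u}\big([H_\partial,\tau_u(A)]\big)\,du.\tag{10}$$

Take $n=16p$ and $\lambda=\eta^{1/8}=e^{-\mu_0\ell/16}$. The condition $|\varepsilon|\le\delta^2$ becomes $|\varepsilon|^p\le\lambda$, which we assume. Normalize $\|O\|=1$ and define
$$g(y)=\sum_{\gamma\in\Gamma_y}\sup_{t\in\mathbb R}e^{-\lambda|t|}\|[\gamma,\tau_t(O)]\|\le4.$$
Put $R=14n^2\ell\ge L+r_0$, and consider $x$ with $\operatorname{dist}(x,Y)>R$. Then $\Lambda$ has side larger than $R$, so Section 4 applies for large $\ell$. Also $B^+\cap Y=\emptyset$.

*Step 1: crossing one block.* Set
$$M=\sum_{y\in B^+}g(y),\qquad K=\sum_{\gamma\in\Gamma_x}\int_{\mathbb R}e^{-\lambda|u|}\|[H_\partial,\tau^B_u(\gamma)]\|\,du.$$
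Apply the first formula in (10) to $\gamma\in\Gamma_x$. The operator $\tau_t^B(\gamma)$ commutes with $O$, and $G_u=[H_\partial,\tau_u^B(\gamma)]$ lies in $\mathcal A_{B^+}$. For $u$ between $0$ and $t$, Lemma 7 gives
$$\|[\tau_{t-u}(G_u),O]\|=\|[G_u,\tau_{u-t}(O)]\|\le\|G_u\|\,e^{\lambda(|t|-|u|)}M.$$
Integrating over $u$, we find
$$g(x)\le KM.\tag{11}$$

The variable $K$ depends only on the potential in $B$. We always have $K\lesssim\lambda^{-1}$. On $\mathcal G$, Proposition 6(a) gives $K\lesssim\eta\lambda^{-2}$. Since $\mathbb P(\mathcal G^c)\lesssim\eta^s$,
$$\mathbb EK^s\lesssim(\eta\lambda^{-2})^s.\tag{12}$$

*Step 2: decoupling.* Define $M'$ as $M$, with $\sigma_t(O)$ in place of $\tau_t(O)$. The operator $H_B$ commutes with both $O$ and $H_{\Lambda\setminus B}$. So $M'$ depends only on the potential outside $B$, and is independent of $K$.

The two formulas in (10), together with Lemma 7, give
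$$\|\tau_t(O)-\sigma_t(O)\|\le\|H_\partial\|\,\lambda^{-1}e^{\lambda|t|}\min(M,M').$$
Hence $|M-M'|\le4|B^+|\,\|H_\partial\|\,\lambda^{-1}\min(M,M')$. It follows that
$$M\lesssim\lambda^{-1}M',\qquad M'\lesssim\lambda^{-1}M.$$
Combine these bounds with (11), (12), independence and the subadditivity of $v\mapsto v^s$:
$$\mathbb Eg(x)^s\lesssim\lambda^{-s}\,\mathbb EK^s\,\mathbb E(M')^s\lesssim\lambda^{-2s}\,\mathbb EK^s\,\mathbb EM^s\lesssim(\eta\lambda^{-4})^s\max_{y\in B^+}\mathbb Eg(y)^s.$$
Here $\eta\lambda^{-4}=\lambda^4$, which is exponentially small in $\ell$. After increasing $\ell_0$ to absorb the polynomial factor, we obtain
$$\mathbb Eg(x)^s\le\lambda^s\max_{|y-x|\le R}\mathbb Eg(y)^s\qquad\text{whenever }\operatorname{dist}(x,Y)>R.\tag{13}$$

*Step 3: iteration.* If $\operatorname{dist}(x,Y)>kR$, we can apply (13) $k$ times. Thus, for every $x\in\Lambda$,
$$\mathbb Eg(x)^s\le4\lambda^{s(\operatorname{dist}(x,Y)/R-1)}\le4\lambda^{-1}e^{-\mu_p\operatorname{dist}(x,Y)},\qquad\mu_p=\frac{s\mu_0}{224\,n^2}.$$
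The rate $\mu_p$ does not depend on $\ell$. Since $\min(4,v)\le4v^s$ for $v\ge0$,
$$\mathbb E\sum_{\gamma\in\Gamma_x}\sup_{|u|\le t}\|[\gamma,\tau_u(O)]\|\le\mathbb E\min\big(4,e^{\lambda t}g(x)\big)\le16\lambda^{-1}e^{\lambda t}e^{-\mu_p\operatorname{dist}(x,Y)}.\tag{14}$$

Let $\lambda_0=e^{-\mu_0\ell_0/16}$ and $\varepsilon_p=\lambda_0^{1/p}$. Estimate (14) holds for every $\lambda>0$ with $|\varepsilon|^p\le\lambda\le\lambda_0$. Choose
$$\lambda=\max\big(|\varepsilon|^p,\ \lambda_0/(1+t)\big).$$
Then $\lambda^{-1}e^{\lambda t}\le e\lambda_0^{-1}(1+t)e^{|\varepsilon|^pt}$. Since $\|[\tau_u(A),O]\|=\|[A,\tau_{-u}(O)]\|$, Lemma 7 and (14) prove the theorem. ∎

## 6. Proof of Theorem 2

**(a)** Write $H=\sum_xV_xn_x+\sum_Z\Phi_Z$, where the $\Phi_Z$ are the deterministic hopping and interaction terms. The current $J=i[H,\mathcal N]$ is a sum of at most $C|\Lambda|^{(d-1)/d}$ bounded terms $J_Z=i[\Phi_Z,\mathcal N]\in\mathcal A_Z$, where $Z$ meets both sides of the cut.

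For $r\ge4r_0$, let $\Sigma=\{x\in\Lambda:|x_1|\le r\}$. Let $\mathcal N'$ count the particles in $\Sigma\cap\{x_1\le0\}$. Then $J=i[H_\Sigma,\mathcal N']$, so
$$\Big\|\int_0^t\tau_u^\Sigma(J)\,du\Big\|=\|\tau_t^\Sigma(\mathcal N')-\mathcal N'\|\le|\Sigma|\le(2r+1)|\Lambda|^{(d-1)/d}.$$

Apply the second formula in (10) with $\Sigma$ in place of $B$. Use Theorem 1 with $O=\Phi_{Z'}$ for each term crossing the boundary of $\Sigma$, and sum over these terms. For $0\le u\le t$ this gives
$$\mathbb E\|\tau_u(J_Z)-\tau_u^\Sigma(J_Z)\|\le C(1+t)^2e^{|\varepsilon|^pt-\mu_pr/2}.$$
Since $\tau_t(\mathcal N)-\mathcal N=\int_0^t\tau_u(J)\,du$, we conclude that
$$\mathbb E\|\tau_t(\mathcal N)-\mathcal N\|\le C|\Lambda|^{(d-1)/d}\Big(r+(1+t)^3e^{|\varepsilon|^pt-\mu_pr/2}\Big).$$
Choosing $r=4r_0+2\mu_p^{-1}\big(3\log(1+t)+|\varepsilon|^pt\big)$ proves (a).

**(b)** Use Section 4 with $n=16p$ and $\eta=|\varepsilon|^{8p}$. Then $\delta=|\varepsilon|^{1/2}$ and $\ell=O(\log(1/|\varepsilon|))$. Below, $o(1)$ denotes deterministic quantities that tend to zero as $\varepsilon\to0$, uniformly in $\Lambda$, $x$ and $T$. Put
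$$I=\sum_{j:\,|y_j-x|\le\ell}\psi_j(x)^2\,(2c_j^*c_j-1),\qquad w=\sum_j\psi_j(x)^4\le1.$$
Then $I\in\mathcal M(\ell)$ and $\|I\|\le1$. On $\mathcal G$, both parts of Proposition 6 and (10) give
$$\sup_{|t|\le T}\|\tau_t(I)-I\|\lesssim\delta+(1+T)^2\eta.$$
The left side is therefore $o(1)$.

Expanding $n_x$ in the modes gives $\langle(2n_x-1)(2c_j^*c_j-1)\rangle=\psi_j(x)^2$. On $\mathcal G$, the modes omitted from $I$ have $|\psi_j(x)|\le N^{1/2}\eta$, so $\langle(2n_x-1)I\rangle\ge w-o(1)$.

Let $\bar A=T^{-1}\int_0^T\tau_t(2n_x-1)\,dt$. By Cauchy–Schwarz and invariance of the trace, on $\mathcal G$,
$$\|\bar A\|_2\ge\langle\bar AI\rangle=\frac1T\int_0^T\big\langle(2n_x-1)\,\tau_{-t}(I)\big\rangle\,dt\ge w-o(1).$$
Since $\mathbb P(\mathcal G^c)=o(1)$, we have $\mathbb E\|\bar A\|_2\ge\mathbb Ew-o(1)$.

It remains to bound $\mathbb Ew$ from below. Hölder's inequality and $\sum_j\psi_j(x)^2=1$ give $w\ge\big(\sum_j|\psi_j(x)|\big)^{-2}$. Since $\|\psi_j\|_1\ge1$, (Loc) gives
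$$\mathbb E\sum_j|\psi_j(x)|\le\sum_y\mathbb E\sum_j|\psi_j(x)\psi_j(y)|\le C_1:=C_0\sum_{y\in\mathbb Z^d}e^{-\mu_0|y|}.$$
By Jensen's inequality, $\mathbb Ew\ge C_1^{-2}$. For small $\varepsilon_p$, this proves (b) with $c_*=1/(2C_1^2)$. ∎
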